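# Center-Outward R-Estimation for Gaussian Vector Copulas: Efficiency and the Critical Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a Gaussian vector copula model, two random vectors become jointly normal once each has been optimally transported to a standard normal law. The two transport maps are nuisance parameters. We determine how accurately the canonical correlations can be estimated when these maps are only assumed to be bi-Lipschitz. Let $d$ be the larger of the two dimensions. For $d\le3$, an R-estimator based on center-outward ranks and signs is asymptotically equivalent to the sample canonical correlations of the unobserved normal vectors. This extends a theorem of Klaassen and Wellner to multivariate margins. For $d=4$, the same estimator is root-$n$ consistent. For $d\ge5$, no estimator is uniformly root-$n$ consistent, and the minimax rate for the squared canonical correlations is $n^{-4/(d+4)+o(1)}$.

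## 1. Introduction

### 1.1 Vector copulas and R-estimation

Semiparametric copula models describe dependence by a Euclidean parameter and leave the margins unspecified. With univariate margins and a Gaussian copula, ignorance of the margins costs very little. Klaassen and Wellner (1997) showed that the normal scores rank correlation has the same limit law as the sample correlation of the latent normal variables, and that normal margins are least favorable. Hoff et al. (2014) and Segers et al. (2014) developed this theory for structured correlation matrices.

Often, however, the dependence of interest is between groups of variables, and the whole distribution of each group is a nuisance. The *vector copulas* of Fan and Henry (2023) address this by replacing marginal distribution functions with optimal transport maps. The Gaussian vector copula also underlies the semiparametric canonical correlation analysis of Bryan et al. (2021) and the graphical models of Zhang et al. (2024). See Sun et al. (2026) for vector copulas in time series.

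As far as we know, estimation theory for this model stops at consistency and at error bounds inherited from the estimation of the maps. Recent central limit theorems for transport potentials and functionals (González-Sanz et al. 2026; Kono 2026) concern a single transport problem. The limit theory of Shi et al. (2021) for center-outward rank correlations concerns independence and contiguous alternatives. This leaves a basic question: "Does the Klaassen–Wellner theorem survive with multivariate margins and, if not, what is the best possible rate?"

We answer this question for the canonical correlations in every dimension. The positive part uses the principle introduced by Hallin, La Vecchia and Liu (2019) for VARMA models: in a central sequence, substitute scores of the *center-outward ranks and signs* (Chernozhukov et al. 2017; Hallin et al. 2021). The substitution is asymptotically free up to dimension three and preserves the parametric rate in dimension four. From dimension five on, that rate is out of reach for every procedure, and we identify the optimal exponent.

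The exponent $4/(d+4)$ is familiar from variance estimation in homoscedastic regression with random design (Robins et al. 2008; Shen et al. 2020). We borrow two ideas from that literature: close pairs of observations, and moment matching. Two new difficulties arise here.

*(i)* The counterpart of the regression function is a transport map, which is determined by the design density. It cannot be perturbed while the design is held fixed. Our lower bound overcomes this by polynomial extrapolation to nonconvex potentials.

*(ii)* The response is itself seen through an unknown map, which destroys homoscedasticity. Our upper bound overcomes this by reweighting the close pairs of both blocks.

### 1.2 A motivating example

Let $U\sim\mathcal N(0,I_d)$ and $Y\sim\mathcal N(0,1)$ be jointly normal, with canonical correlation $\rho$. Suppose that we observe $Y$ and the solution $X$ of
$$U=X+h\nabla\varphi(X/h),$$
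where $h$ is small and $\varphi$ is an unknown oscillating function with small Hessian.

For $d=1$, the samples of $X$ and $U$ have the same ranks, so the distortion is harmless. In higher dimensions, few observations have a neighbor within distance $h$. The displacements then resemble independent measurement errors, which attenuate $\rho$ by an amount of order $h^2$. The distortion also leaves a trace in the density of $X$, and one might hope to use that trace to correct the attenuation. Section 4 shows that, in the worst case, this does not improve the exponent.

### 1.3 Outline of the paper

Section 2 describes the model. Section 3 defines the R-estimator and gives its asymptotics. Section 4 contains the lower and upper bounds beyond dimension four, and Section 5 concludes. Appendix A constructs the priors for the lower bound. The propositions are proved in Appendix B.

## 2. The Gaussian vector copula model

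### 2.1 Notation and assumptions

We observe i.i.d. copies $(X_i,Y_i)$, $i=1,\dots,n$, of $(X,Y)\in\mathbb R^{d_1}\times\mathbb R^{d_2}$. Put $d:=\max(d_1,d_2)$, and fix $\bar\rho\in(0,1)$ and $\kappa>1$. A prime denotes transposition.

**Assumption (A1).** There are gradients $F,G$ of convex functions such that
$$\binom UV:=\binom{F(X)}{G(Y)}\sim\mathcal N\left(0,\begin{pmatrix}I&\Omega\\ \Omega'&I\end{pmatrix}\right),\qquad\|\Omega\|_{\rm op}\le\bar\rho .$$

**Assumption (A2).** The potentials of $F$ and $G$ are $\kappa^{-1}$-strongly convex, and $F$ and $G$ are $\kappa$-Lipschitz.

By McCann (1995), $F$ and $G$ are determined by the margins. By Caffarelli's (2000) contraction theorem, (A2) covers all marginal densities $e^{-W}$ with $\kappa^{-2}I\le\nabla^2W\le\kappa^2I$. It also allows discontinuous densities.

Let $\Theta_\kappa$ be the set of such triples $\theta=(\Omega,F,G)$. The parameters of interest are the *canonical correlations* $\rho_1\ge\rho_2\ge\cdots$, that is, the singular values of $\Omega$. They determine the copula up to orthogonal transformations of $U$ and $V$. They also give the mutual information $-\frac12\sum_j\log(1-\rho_j^2)$ of $X$ and $Y$. For an estimator $t=(t_j)$ of their squares, put
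$$L(t,\theta):=\max_j|t_j-\rho_j^2|.$$

### 2.2 The role of Assumption (A2)

Univariate margins need no restriction of this kind. For multivariate margins, some uniform restriction is unavoidable.

**Proposition 2.1.** *Let $d\ge2$. For every $n$ and every estimator $t$,*
$$\sup_{\kappa>1}\ \sup_{\theta\in\Theta_\kappa}{\rm P}_\theta\big(L(t,\theta)\ge\bar\rho^2/4\big)\ge1/3 .$$

## 3. R-estimation

### 3.1 Mapping the observations to a Gaussian grid

Put $\epsilon_n:=n^{-2/\max(d,3)}$, and let $W_2$ denote the quadratic Wasserstein distance. Ledoux and Zhu (2021) show that, in dimension $k\ge3$, the expected value of $W_2^2$ between $\mathcal N(0,I_k)$ and an $n$-sample from it is $O(n^{-2/k})$. By projection, it is $O(\epsilon_n)$ in dimensions $d_1$ and $d_2$. Hence there are deterministic $n$-point grids in $\mathbb R^{d_1}$ and $\mathbb R^{d_2}$ with the following property.

**Assumption (A3).** The squared $W_2$-distance between the empirical measure of each grid and the standard normal law is $O(\epsilon_n)$.

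Let $\hat U_1,\dots,\hat U_n$ be the ordering of the first grid that minimizes $\sum_i\|X_i-\hat U_i\|^2$. Define $\hat V_i$ in the same way from the $Y_i$. The direction of $\hat U_i$ is a center-outward sign, and its length is the van der Waerden score of a center-outward rank. We transport directly to the grid of scores, a variant considered by Deb et al. (2021) and Hallin and Mordant (2021).

### 3.2 The R-estimator: definition and asymptotics

Let $S$ be the empirical second-moment matrix of the vectors $(U_i',V_i')'$. In the centered normal model with covariance $\Sigma$, the central sequence is $\frac12n^{1/2}\Sigma^{-1}(S-\Sigma)\Sigma^{-1}$.

Replacing $(U_i,V_i)$ with $(\hat U_i,\hat V_i)$ turns $S$ into a matrix $\hat S$ and gives a rank-based central sequence. The corresponding one-step update is $\hat S$, whatever the preliminary estimator. We therefore define the R-estimators $\hat\rho_j$ as the singular values of $\hat S_{11}^{-1/2}\hat S_{12}\hat S_{22}^{-1/2}$. Denote by $\hat\rho_j^{\,\circ}$ their oracle counterparts, computed from $S$.

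**Proposition 3.1.** *Under Assumptions (A1)–(A3), uniformly over $\Theta_\kappa$,*
$$\max_j|\hat\rho_j-\hat\rho_j^{\,\circ}|=O_{\rm P}(\epsilon_n).$$
*In particular, the $\hat\rho_j$ are uniformly root-$n$ consistent for $d\le4$. For $d\le3$ and any simple nonzero $\rho_j$,*
$$n^{1/2}(\hat\rho_j-\rho_j)\to\mathcal N\big(0,(1-\rho_j^2)^2\big).$$

In the submodel with centered normal margins, $\hat\rho_j^{\,\circ}$ is the maximum likelihood estimator. For $d\le3$, the R-estimator thus attains the information bound of that submodel and keeps the same limit law under all margins satisfying (A2). Normal margins are therefore least favorable.

## 4. Beyond dimension four

### 4.1 A lower bound

**Proposition 4.1.** *Let $d\ge5$. For every $\kappa>1$ and $\varepsilon>0$,*
$$\liminf_{n\to\infty}\ \inf_t\ \sup_{\theta\in\Theta_\kappa}{\rm P}_\theta\big(|t_1-\rho_1^2|\ge n^{-4/(d+4)-\varepsilon}\big)\ge1/2 .$$

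The proof uses only one unknown margin, and $\kappa$ may be arbitrarily close to one.

### 4.2 A matching upper bound

Put $r:=n^{-4/(d+4)}$, $h:=r^{1/2}$, and $b:=h\lceil n^{-\eta}/h\rceil$, where $\eta>0$ is small. Partition each sample space into cubes of side $b$, called *cells*, and subdivide these into *small cubes* of side $h$. For cells $a,c,\tilde c$, define
$$\pi_0(a,c):={\rm P}_\theta(X\in a,\ Y\in c),$$
$$\pi_1(a,c,\tilde c):=h^{-d_1}{\rm P}_\theta(X_1,X_2\text{ lie in the same small cube of }a,\ Y_1\in c,\ Y_2\in\tilde c).$$
Define $\pi_2$ by exchanging the two blocks.

Let $\pi(\theta)$ collect the entries of these three tables. Let $\hat\pi$ be its unbiased estimator, obtained by averaging over observations or over ordered pairs of distinct observations. Write $H(\pi,\tilde\pi):=\|\sqrt\pi-\sqrt{\tilde\pi}\|_{\ell^2}$. From a countable $H$-dense subset of $\Theta_\kappa$, choose $\tilde\theta$ minimizing $H(\hat\pi,\pi(\cdot))$ up to an error $r$. Let $\tilde t$ be the vector of its squared canonical correlations.

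**Proposition 4.2.** *Let $d\ge4$ and $\varepsilon>0$. For $\eta$ small enough,*
$$\sup_{\theta\in\Theta_\kappa}{\rm P}_\theta\big(L(\tilde t,\theta)>n^{-4/(d+4)+\varepsilon}\big)\to0 .$$

Both bounds carry over to mutual information. Indeed, it is a Lipschitz function of the $\rho_j^2$, and the hypotheses used for Proposition 4.1 have a single nonzero canonical correlation.

## 5. Conclusions and perspectives

Under bi-Lipschitz transport maps, the canonical correlations of a Gaussian vector copula admit uniformly root-$n$ consistent estimators if and only if $d\le4$. Center-outward ranks and signs provide such estimators whenever they exist, and the Klaassen–Wellner theorem holds for $d\le3$. For $d\ge5$, the minimax exponent for the squared canonical correlations is $4/(d+4)$.

We have not determined the optimal constant for $d=4$, the subpolynomial factor for $d\ge5$, or the rate for the singular vectors of $\Omega$. The R-estimator only requires solving two assignment problems, whereas the estimator of Section 4.2 is a theoretical construction. A practical version of the latter would be useful.

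## Appendix A. Technical material: construction of the priors

Throughout this appendix, $d\ge4$, $m:=9$, and $D:=md+1$. For smooth $\varphi:\mathbb R^d\to\mathbb R$, write
$$\delta:=\nabla\varphi,\qquad p:=\det(I+\nabla^2\varphi).$$
No convexity is imposed before Lemma A.4.

Let $\mathcal A$ be the space of polynomials of degree at most $D$ in the values of $\varphi$ and its derivatives at finitely many points. Let $\mathcal O\subset\mathcal A$ consist of the products $\prod_{i=1}^kp(z_i)$ and the components of $\delta(z_1)\prod_{i=1}^kp(z_i)$, for $1\le k\le m$. Our aim is to construct two random fields that nearly agree on $\mathcal O$ but have different displacement variances.

**Lemma A.1.** *Let $B\subset\mathbb R^d$ be open and connected. Let $W\in C_c^\infty(B;\mathbb R^d)$ satisfy $\int W=0$ and $\int W(z)z'\,dz=tI$ for some $t$. Then $W$ is a finite linear combination of fields*
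$$\mathcal J(\Psi):=\det(\nabla^2\Psi)\nabla\Psi,\qquad\Psi\in C_c^\infty(B).$$

*Proof.* Since $\mathcal J$ is polynomial, the span of its values contains its directional derivatives. Differentiate in the direction $\psi\in C_c^\infty(B)$, at a function equal to $z'Mz/2+v'z$ near the support of $\psi$. This gives
$${\rm tr}\big({\rm cof}(M)\nabla^2\psi\big)(Mz+v)+\det(M)\nabla\psi .$$
Varying $v$ and the positive definite matrix $M$ shows that the span contains every field $v\,\partial_i\partial_j\psi$.

On a connected open set, a test function with zero integral is the divergence of a test field. Applying this twice shows that the span contains every test field whose moments of orders zero and one vanish. Finally, $M=I$ and $v=0$ give $z\Delta\psi+\nabla\psi$, which has integral zero and first moment $I\int\psi$. $\square$

Let $dg$ be the measure on rigid motions that is Lebesgue on translations and Haar probability on $O(d)$. Write $\psi^g:=\psi\circ g^{-1}$. We consider operators on $\mathcal A$ of the form
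$$\mathcal Lf(\varphi)=\int\sum_jc_j\,f\big((1-\zeta_j^g)\varphi+\psi_j^g\big)\,dg,\tag{A.1}$$
where the sum is finite, $\sum_jc_j=0$, and $\zeta_j,\psi_j\in C_c^\infty$. The integrand vanishes unless a moved support contains one of the points involved in $f$.

These operators form a vector space. They annihilate constants, do not raise degrees, and introduce no new points. Moreover,
$$\mathcal L(f_1f_2)=f_1\mathcal Lf_2+f_2\mathcal Lf_1\tag{A.2}$$
whenever the points of $f_1$ are far enough from those of $f_2$.

**Lemma A.2.** *Given real numbers $t_l$ for the even integers $2\le l\le d$, there is an operator (A.1) such that $\mathcal Lf=0$ for all $f\in\mathcal O$ and $\mathcal L\big(p(z)\|\delta(z)\|^l\big)\equiv t_l$.*

*Proof.* Write $[c^a]$ for the coefficient of $c^a$ in a polynomial of degree at most $D$. For $a\ge1$, this is a fixed linear combination of the values at $c=0,\dots,D$, with weights summing to zero. It can therefore be used in (A.1). It suffices to integrate over translations, since averaging over $O(d)$ preserves the conclusions.

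We construct, for each $l$, an operator annihilating $\mathcal O$ for which all the $t_k$ are constants, $t_l\ne0$, and $t_k=0$ for $k<l$. The lemma then follows by taking linear combinations.

*Step 1: the construction for $l=2$.* Let $\varphi_0(z):=\sum_k\vartheta(z_k)$, where $\vartheta$ is smooth, 1-periodic, and equal to $-s^2/2$ for $|s|\le1/4$. Within distance $1/4$ of the edges of $\mathbb Z^d$, the matrix $I+\nabla^2\varphi_0$ has rank at most one.

For $i=1,\dots,m$, let $\Gamma_i$ be the union of the lattice edges on the boundary of $[-m-i,m+i]^d$. Let $B_i$ be its open $1/5$-neighborhood, which is connected. Choose cutoffs $\zeta_i$ with disjoint supports and $\zeta_i=1$ on $B_i$. Choose even functions $\beta_i\in C_c^\infty(B_i)$ with integral one.

Put $x_0:=0$ and $x_k:=me_k$ for $1\le k\le d$. Every $\Gamma_i$ meets every $\Gamma_j+x_k$ with $k\ge1$. For $k=1$, a common point is $(m+i,m+j,0,\dots,0)$ if $j\le i$, and $(-j,m+i,0,\dots,0)$ otherwise.

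For a tuple $A=(A_0,\dots,A_d)$ of subsets of $\{1,\dots,m\}$, define
$$\varphi_A:=\varphi_0+(\varphi-\varphi_0)\prod_{k=0}^d\prod_{i\in A_k}\big(1-\zeta_i(\cdot-x_k)\big),$$
and let $p_A$ be the corresponding determinant.

Suppose that all $A_k$ are nonempty. Then $B_A:=\bigcup_k\bigcup_{i\in A_k}(B_i+x_k)$ is connected, and $\varphi_A=\varphi_0$ on it. The field
$$W_A:=\sum_{k=1}^de_k\big(\beta_{\min A_k}(\cdot-x_k)-\beta_{\min A_0}\big)$$
has integral zero and first moment $mI$. By Lemma A.1, $W_A=\sum_ja_{A,j}\mathcal J(\Psi_{A,j})$ with $\Psi_{A,j}\in C_c^\infty(B_A)$. Put $s(A):=\prod_k(-1)^{|A_k|+1}$ and
$$\mathcal Bf(\varphi):=\sum_As(A)\sum_ja_{A,j}\,[c^{d+1}]f(\varphi_A+c\Psi_{A,j}),$$
where $A$ runs over the tuples of nonempty sets. Let $\mathcal L$ be the integral of the translates of $\mathcal B$.

*Step 2: $\mathcal L$ annihilates $\mathcal O$.* On the support of $\Psi=\Psi_{A,j}$, we have $p_A=0$, and the determinant associated with $\varphi_A+c\Psi$ is divisible by $c^{d-1}$. A single determinant has degree at most $d$ in $c$. A product of two determinants at points of this support is divisible by $c^{2d-2}$, and $2d-2>d+1$. Hence
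$$[c^{d+1}]\prod_ip(z_i)=0,\qquad[c^{d+1}]\,\delta(z_1)\prod_ip(z_i)=\mathcal J(\Psi)(z_1)\prod_{i\ge2}p_A(z_i).$$
It remains to consider
$$\sum_As(A)\,W_A(z_1)\prod_{i\ge2}p_A(z_i).\tag{A.3}$$

The last product involves at most $m-1$ points. For each $k$, it therefore does not depend on whether some index belongs to $A_k$. Any set function $u$ with this property satisfies
$$\sum_{E\ne\emptyset}(-1)^{|E|+1}u(E)=u(\emptyset).$$
Apply this identity, in each term of $W_A$, to all the sets $A_k$ that do not appear in that term. Since $\varphi_0$ is periodic, the translate of (A.3) by $y$ becomes $\sum_{k=1}^de_k\{\alpha(y+x_k)-\alpha(y)\}$, where
$$\alpha(y):=\sum_{E\ne\emptyset}(-1)^{|E|+1}\beta_{\min E}(z_1-y)\prod_{i\ge2}p_{E,y}(z_i)$$
and $p_{E,y}$ is the determinant associated with $\varphi+\sum_{i\in E}\zeta_i(\cdot-y)\{\varphi_0(\cdot-y)-\varphi\}$. The function $\alpha$ is continuous and compactly supported, so the integral over $y$ vanishes.

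*Step 3: the constants.* The coefficient $[c^{d+1}]\,p\|\delta\|^l$ vanishes outside the support of $\Psi$, and $\varphi_A=\varphi_0$ near that support. Thus $\mathcal L(p\|\delta\|^l)$ is a constant.

For $l=2$, put $F_c:=z+\nabla\varphi_0+c\nabla\Psi$, and expand $\|\delta\|^2=\|F_c\|^2-2z'F_c+\|z\|^2$. By Stokes' theorem, the integral of $\det(\nabla F_c)\|F_c\|^2$ over a large ball does not depend on $c$. The term $p\|z\|^2$ has degree at most $d$. Since $\sum_As(A)=1$,
$$t_2=-2\sum_As(A)\int z'W_A(z)\,dz=-2md\ne0 .$$

*Step 4: the construction for $4\le l\le d$.* Use a cutoff to replace $\varphi$ with $-\|z\|^2/2$ on the unit ball, add $c\Psi$, and apply $[c^{d+l-1}]$. Here $\Psi(z):=-\int_{\|z\|}^1q$, where $q\in C_c^\infty(0,1)$ is nonnegative and not identically zero.

On the support of $\Psi$, we have $p=c^d\det\nabla^2\Psi$ and $\delta=c\nabla\Psi-z$. Elements of $\mathcal O$ thus contain only powers of $c$ congruent to $0$ or $1$ modulo $d$, and they are annihilated. The $t_k$ are again constants, and they vanish for even $k<l$ by degree. In polar coordinates, $t_l$ is a positive multiple of
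$$-\int_0^1s\,q(s)^{d+l-2}\,dq(s)=\frac1{d+l-1}\int_0^1q(s)^{d+l-1}ds>0.\qquad\square$$

Let $\mathcal K$ be the space of families $K=(K_1,\dots,K_D)$ in which $K_N(z_1,\dots,z_N)$ is smooth, symmetric, invariant under rigid motions, and zero when $\{z_1,\dots,z_N\}$ has large enough diameter. Treating the $K_N$ as cumulants, and differentiating the resulting moment kernels, defines a linear functional ${\rm E}_K$ on $\mathcal A$.

Fix $\varepsilon_1>0$. Let $\mathcal K^+\subset\mathcal K$ be the convex cone of families
$$K_N(z_1,\dots,z_N)=\iint\prod_i\psi^g(z_i)\,dg\,\mu(d\psi),$$
where $\mu$ is a finite positive measure on a countable bounded subset of $C_c^\infty$ whose members satisfy $\|\nabla\psi\|,\|\nabla^2\psi\|\le\varepsilon_1$. For such a family, ${\rm E}_K$ is a true expectation. It is that of the field $\sum\psi^g$, where the sum runs over a Poisson process with intensity $dg\,\mu(d\psi)$.

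**Lemma A.3.** *For every $\varepsilon_1>0$, $\mathcal K=\mathcal K^+-\mathcal K^+$.*

*Proof.* Let $\chi\in C_c^\infty$ have integral one. Then $K_N$ is the integral of the translates of the symmetric test function $T_N:=K_N\cdot N^{-1}\sum_i\chi(z_i)$.

Expand $T_N$ in a real Fourier series on a large cube, and multiply by cutoffs. The coefficients $a_\xi$ decrease faster than any power. Absorbing $|a_\xi|^{1/(2N)}$ into each of the $N$ factors leaves summable weights and a bounded family of factors in $C_c^\infty$. Symmetrization and polarization then give $T_N=\int\psi^{\otimes N}\sigma_N(d\psi)$ for a finite signed measure $\sigma_N$.

Choose distinct small numbers $s_1,\dots,s_D>0$. By Vandermonde's determinant, there are weights $v_j$ with $\sum_jv_js_j^k=1\{k=N\}$ for $1\le k\le D$. Replacing each $\psi$ with the functions $s_j\psi$, weighted by $v_j$, makes the functions small and cancels all orders other than $N$. Sum over $N$, average over $O(d)$, and separate positive and negative parts. $\square$

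**Lemma A.4.** *Let $J\in\mathbb N$ and $\varepsilon_0>0$. There are constants $C,R$ and, for each $\lambda\in(0,1)$, two stationary smooth random fields $\varphi$, with expectations ${\rm E}^0$ and ${\rm E}^1$, such that:*

*(i) $\|\nabla\varphi\|,\|\nabla^2\varphi\|\le\varepsilon_0$, and the values of $\varphi$ and its derivatives on sets at mutual distances greater than $R$ are independent;*

*(ii) $|{\rm E}^1f-{\rm E}^0f|\le C\lambda^J$ for all $f\in\mathcal O$;*

*(iii) $|{\rm E}^1[p\,\delta^\nu]-{\rm E}^0[p\,(\delta+\lambda^{1/2}Z)^\nu]|\le C\lambda^J$ for all multi-indices $|\nu|\le d$, where $p,\delta$ are evaluated at the same point and $Z\sim\mathcal N(0,I_d)$ is independent of $\varphi$.*

*Proof.* Take $\varepsilon_1:=\varepsilon_0/(2J+1)$. We construct, order by order in $\lambda$,
$$K^0=\sum_{k=1}^J\lambda^kK^{0,k},\qquad K^1=\sum_{k=1}^J\lambda^kK^{1,k},\qquad\mathcal L=\sum_{k=1}^J\lambda^k\mathcal L_k,$$
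with $K^{0,k},K^{1,k}\in\mathcal K^+$. The aim is the identity of formal power series
$${\rm E}_{K^1}f={\rm E}_{K^0}\,e^{\mathcal L}f\pmod{\lambda^{J+1}},\qquad f\in\mathcal A.\tag{A.4}$$

Suppose that the terms of order less than $k$ have been chosen. Take $\mathcal L_k$ from Lemma A.2, with $t_l$ equal to the coefficient of $\lambda^k$ in
$${\rm E}_{K^0}\big[p\,\big({\rm E}_Z\|\delta+\lambda^{1/2}Z\|^l-\|\delta\|^l\big)\big].$$
The expression in brackets is a polynomial in $\lambda$ without constant term. This coefficient therefore involves only terms already chosen.

The coefficient of $\lambda^k$ in the cumulants of ${\rm E}_{K^0}e^{\mathcal L}$ has the form $K^{0,k}+Q^k$, where $Q^k$ is now determined. The kernels of $Q^k$ are smooth, symmetric, and invariant. By (A.2), the functional ${\rm E}_{K^0}e^{\mathcal L}$ factorizes over sufficiently distant groups of points, so its cumulants vanish on configurations of large diameter. Hence $Q^k\in\mathcal K$, and Lemma A.3 provides a decomposition $Q^k=K^{1,k}-K^{0,k}$. This completes the induction. Since $\mathcal L$ commutes with differentiation in the points, equality of the cumulants gives (A.4).

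For $f\in\mathcal O$, we have $e^{\mathcal L}f=f$. For $f=p\|\delta\|^l$, we have $e^{\mathcal L}f=f+\mathcal Lf$. The expectations under $K^0$ and $K^1$ are polynomials in $\lambda$ with coefficients bounded uniformly in the points. Thus the two Poisson fields satisfy (ii), and they satisfy (iii) for the radial polynomials $\|\delta\|^l$. Invariance under $O(d)$ gives (iii) in full.

Finally, let all the functions $\psi$ be supported in the centered ball of radius $R_0$. Delete every Poisson point that has more than $2J$ others within distance $2R_0$. The resulting fields satisfy (i). A deletion affects a given location with probability $O(\lambda^{2J+2})$. By the Cauchy–Schwarz inequality, (ii) and (iii) are preserved. $\square$

## Appendix B. Proofs

**Proof of Proposition 2.1.**

Assume that $d_1\ge2$. Take $G$ to be the identity and $\Omega=\bar\rho e_2e_1'$. Let $\psi:\mathbb R\to\mathbb R$ take independent standard normal values on short intervals that partition a long interval.

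For fixed $n$, the mixture law of $n$ observations of $(U+\psi(U_1)e_2,V)$ can be made arbitrarily close, in total variation, to that of $n$ independent copies of $(U+Ze_2,V)$, where $Z\sim\mathcal N(0,1)$. The latter vector is normal, with $\rho_1^2=\bar\rho^2/2$. Since $U_2$ is conditionally a nondegenerate normal variable, we may approximate further and assume that $\psi$ has finitely many realizations, all in $C_c^\infty$.

Choose $\chi\in C_c^\infty$ with $\chi(s)=s$ on $[-M,M]$ and $\|\ddot\chi\|_\infty\|\psi\|_\infty\le1/2$. With $s:=x_2/\tau$, put
$$\Phi(x):=\tfrac12\sum_{k\ne2}x_k^2+\tau\big\{s^2/2-\chi(s)\psi(x_1)\big\}.$$
This is an explicit instance of the passage from optimal to triangular maps studied by Carlier et al. (2010).

For small $\tau$, the map $F=\nabla\Phi$ satisfies (A2) for some $\kappa$. Let $\tau\to0$ and then $M\to\infty$. In the coordinates $(x_1,s,x_3,\dots)$, this map converges locally in $C^1$ to $(x_1,s-\psi(x_1),x_3,\dots)$. By Scheffé's lemma, we obtain a mixture of models with $\rho_1^2=\bar\rho^2$ that is within total variation $1/3$ of a normal model with $\rho_1^2=\bar\rho^2/2$. Le Cam's two-point inequality concludes the proof. $\square$

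**Proof of Proposition 3.1.**

We start with a standard stability argument; compare Manole et al. (2024). Let $\Phi^*$ be the conjugate of the potential of $F$, so that $X_i=\nabla\Phi^*(U_i)$. Among all orderings $(a_i)$ of the grid, $(\hat U_i)$ minimizes
$$\sum_i\big\{\Phi^*(a_i)-\Phi^*(U_i)-X_i'(a_i-U_i)\big\}.$$
Each summand lies between $\|a_i-U_i\|^2/(2\kappa)$ and $\kappa\|a_i-U_i\|^2/2$. Hence $n^{-1}\sum\|\hat U_i-U_i\|^2$ is at most $\kappa^2$ times the squared $W_2$-distance between the grid and the $U$-sample. That squared distance is $O_{\rm P}(\epsilon_n)$.

Now write the least squares decompositions
$$\hat U_i=AU_i+u_i,\qquad\hat V_i=BV_i+v_i,\qquad\sum u_iU_i'=0,\quad\sum v_iV_i'=0 .$$
Then $A$ and $B$ tend to the identity in probability, and $n^{-1}\sum(\|u_i\|^2+\|v_i\|^2)=O_{\rm P}(\epsilon_n)$. Moreover,
$$n^{-1}\sum u_iV_i'=n^{-1}\sum u_i(V_i-\Omega'U_i)'.$$
The $u_i$ are functions of the $X$-sample, while the $V_i-\Omega'U_i$ are centered, i.i.d., and independent of that sample. The last display is therefore $O_{\rm P}((\epsilon_n/n)^{1/2})$. The same holds for $n^{-1}\sum U_iv_i'$.

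Bounding the remaining terms by the Cauchy–Schwarz inequality gives
$$\hat S={\rm diag}(A,B)\,S\,{\rm diag}(A,B)'+O_{\rm P}(\epsilon_n).$$
Canonical correlations are invariant under invertible block-diagonal transformations. They are Lipschitz functions of the matrix when its diagonal blocks are near the identity. This proves the first claim, and all bounds are uniform. The other claims follow from the classical theory of $\hat\rho_j^{\,\circ}$ (Anderson 2003). $\square$

For the lower bound, we use the following case of Theorem 1 of Ueltschi (2004). Let $\mu$ be a finite measure on a space with a symmetric measurable incompatibility relation. Put
$$\mathcal Z(\mu):=\sum_{k\ge0}\frac1{k!}\,\mu^{\otimes k}\{\text{pairwise compatible }k\text{-tuples}\}.$$
Suppose that the elements incompatible with any given element have mass at most $1/e$. Then
$$\log\mathcal Z(\mu)=\sum_{k\ge1}\int u_k\,d\mu^{\otimes k},\qquad\sup_{A}\ \sum_{k\ge1}k\int|u_k(A,\cdot)|\,d\mu^{\otimes(k-1)}\le e,\tag{B.1}$$
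where the functions $u_k$ are symmetric and do not depend on $\mu$.

**Proof of Proposition 4.1.**

*Step 1: the hypotheses.* Assume that $d_1=d$, and take $G$ to be the identity. In this proof, put
$$a:=n^{-2/(d+4)},\qquad h:=a/\log n,\qquad\lambda:=n^{-\varepsilon/2},\qquad s:=(1+\lambda h^2)^{1/2}.$$
Apply Lemma A.4 with $J\ge4/\varepsilon$, so that $\lambda^J\le n^{-2}\le a^{d+1}$.

Under hypothesis 1, draw $\varphi$ according to ${\rm E}^1$, and set $F(x)=x+h\delta(x/h)$ and $\Omega=\bar\rho e_1e_1'$. Under hypothesis 0, draw $\varphi$ according to ${\rm E}^0$, and divide both expressions by $s$. For small $\varepsilon_0$ and large $n$, all these parameters belong to $\Theta_\kappa$. The two values of $\rho_1^2$ differ by at least $\bar\rho^2\lambda h^2/2$. It therefore suffices to show that the total variation distance between the two mixtures tends to zero.

Let $\gamma_1$ be the density of $(U,V)$ under hypothesis 1, and put $\gamma_0(x,y):={\rm E}\gamma_1(x+h\lambda^{1/2}Z,y)$. Given $\varphi$, the density of an observation under hypothesis $j$ is
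$$p(x/h)\,\gamma_j\big(x+h\delta(x/h),y\big).\tag{B.2}$$

*Step 2: clusters.* We may let the sample size be Poisson with mean $2n$, since it then exceeds $n$ with probability tending to one. Join two observations when their $x$-coordinates are within distance $Rh$, and call the connected components *clusters*.

Let $\mathcal G$ be the event that all observations have norm at most $\log n$ and all clusters have at most nine points. The density of $X$ is bounded, so the expected number of connected sets of ten points is $O(n(nh^d)^9)$. This tends to zero for $d\ge5$. Hence $\mathcal G$ has probability tending to one under both hypotheses, and we may condition on it.

For a cluster $A$, let $M_j(A)$ be the ${\rm E}^j$-expectation of the product of (B.2) over its points. On $\mathcal G$, the ratio $M_j(A)/\prod_A\gamma_1$ is bounded away from zero and infinity. Put $\ell(A):=\log(M_1(A)/M_0(A))$.

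For a single point, expand $\gamma_1$ to order $d$ and use Lemma A.4(iii). For larger clusters, use Lemma A.4(ii) together with
$$\gamma_j(x+h\delta,y)/\gamma_1(x,y)=1+h\delta'\nabla_x\log\gamma_1(x,y)+O(a^2).$$
This gives
$$|\ell(A)|\le Ca^{d+1}\ \text{ if }|A|=1,\qquad|\ell(A)|\le Ca^2\ \text{ if }2\le|A|\le9.\tag{B.3}$$

*Step 3: the Hellinger affinity.* On the set of clusters allowed by $\mathcal G$, define
$$\mu_t(dA):=\frac{(2n)^{|A|}}{|A|!}M_0(A)e^{t\ell(A)}\,dA,\qquad0\le t\le1 .$$
Call two clusters incompatible if a point of one is joined to a point of the other. By Lemma A.4(i), the mixture densities factorize over clusters. Consequently, the Hellinger affinity of the two conditional laws is
$$\mathcal Z(\mu_{1/2})\big/\big(\mathcal Z(\mu_0)\mathcal Z(\mu_1)\big)^{1/2}.$$

The clusters incompatible with a given one have $\mu_t$-mass $O(nh^d)=o(1)$. Thus (B.1) applies to $2\mu_t$, which also justifies termwise differentiation in $t$. Using $(\sum_{i\le k}\ell(A_i))^2\le k\sum_i\ell(A_i)^2$, the inequality $k\le2^{k-1}$, and (B.3), we get
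$$\Big|\frac{d^2}{dt^2}\log\mathcal Z(\mu_t)\Big|\le e\int\ell^2d\mu_t\le C\big(na^{2d+2}+n^2h^da^4\big).$$
The first term tends to zero, and $n^2h^da^4=(\log n)^{-d}$. The affinity therefore tends to one. $\square$

For the upper bound, we return to the notation of Section 4.2. A *step function* is a function that is constant on cells. Group the cells into cubic *blocks* of side $k_0b$.

**Lemma B.1.** *Given $J$ and $C_1$, there are constants $k_0$ and $C$ with the following property. Let $F$ satisfy (A2). On a block $E$, let $\psi$ be bounded, and let $\varpi>0$ satisfy $\sup\varpi\le C_1\inf\varpi$. Then there is a step function $\omega$ with $\sup_E|\omega\varpi|\le C\sup_E|\psi|$ and*
$$\int_{F(E)}(\omega\varpi-\psi)(F^{-1}(u))\,Q(u)\,du=0$$
*for every polynomial $Q$ of degree less than $J$.*

*Proof.* Work in the variable $u$, rescaled by $1/(k_0b)$. The image of $E$ has bounded diameter and contains a ball of fixed radius. The images of its cells have diameter $O(1/k_0)$.

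For a polynomial $Q$, put $\mathcal SQ:=\varpi\int_aQ\big/\int_a\varpi$ on each image cell $a$. Then $|\mathcal SQ|\le C_1\sup|Q|$, and $\mathcal SQ-Q$ has integral zero on each image cell. By equivalence of norms on polynomials of degree less than $J$,
$$\Big|\int(\mathcal SQ-Q)\tilde Q\Big|\le Ck_0^{-1}\|Q\|_{L^2}\|\tilde Q\|_{L^2}.$$
For large $k_0$, the bilinear form $\int(\mathcal SQ)\tilde Q$ is thus uniformly coercive. Solve $\int(\mathcal SQ)\tilde Q=\int\psi\tilde Q$ for all $\tilde Q$, and set $\omega\varpi:=\mathcal SQ$. $\square$

Suppose that $\xi$ is bounded and has these vanishing moments on the image of every block. Taylor's formula then gives, for smooth $k$ and large $n$,
$$\Big|\int\xi k\,du\Big|\le Cb^J\|\xi\|_\infty\int\sup_{\|z-u\|\le1}\|\nabla^Jk(z)\|\,du.\tag{B.4}$$

**Proof of Proposition 4.2.**

Write $A\lesssim B$ for $|A|\le Cn^{C_0\eta}B$, where $C_0$ depends only on $d$, and $C$ depends only on $d,\kappa,\bar\rho,\eta$. Write $A\approx B$ for $A-B\lesssim r$. Fix $J\ge3/\eta$.

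*Step 1: reduction to a deterministic statement.* The marginal densities are bounded. By the variance formula for U-statistics, an entry of $\hat\pi$ with mean $\pi$ has variance at most
$$C\pi\big(n^{-1}+n^{-2}h^{-d}\big)\le Cr^2\pi .$$
Its expected contribution to $H^2$ is therefore at most $\min(Cr^2,2\pi)$.

At most $(C\log n/b)^{3d}$ entries involve only cells that meet $\{\|F\|\le\log n\}$ or $\{\|G\|\le\log n\}$. The other entries have total mass $O(n^{-2})$. By Markov's inequality, with probability tending to one uniformly,
$$H(\pi(\theta),\pi(\tilde\theta))\lesssim r.\tag{B.5}$$
We show that $\rho_j^2\approx\tilde\rho_j^2$ for any two parameters satisfying (B.5). A tilde refers to $\tilde\theta$.

*Step 2: step functions that act linearly.* Put $Tg:={\rm E}[g(Y)\mid X]$. Given $U$, the vector $V$ is $\mathcal N(\Omega'U,\Sigma)$, where $\Sigma:=I-\Omega'\Omega\ge(1-\bar\rho^2)I$. As a function of $U$, therefore, $Tg$ has derivatives of each order bounded by $C\|g\|_\infty$.

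Let $\tau$ truncate each coordinate at $\pm\log n$. On each block, apply Lemma B.1 with $\varpi=1$ to $\tau\circ F$ minus its value at one point, and add that value back. Do the same for $G$. By (B.4), this gives vector-valued step functions $f,g$, uniformly within $Cb$ of $\tau\circ F$ and $\tau\circ G$, such that
$$\|{\rm E}[f(X)\mid Y]-\Omega V\|_{L^2}+\|Tg-\Omega'U\|_{L^2}\lesssim n^{-2}.\tag{B.6}$$
Define $\tilde f,\tilde g$ in the same way from $\tilde\theta$. Put $N_1:={\rm E}[U\tilde f(X)']$ and $N_2:={\rm E}[V\tilde g(Y)']$, with expectations under $\theta$.

We claim that $N_1,N_2\to I$ uniformly. Along any sequence satisfying (B.5), the Prokhorov distance between the two laws of $X$ tends to zero. Translate so that $F(0)=0$. Both sequences of laws are then tight, so $\tilde F(0)$ is bounded. By the Arzelà–Ascoli theorem, $F$ and $\tilde F$ have locally uniform subsequential limits. These are gradients of convex functions pushing the same law to $\mathcal N(0,I)$, so they coincide by McCann's uniqueness theorem. Dominated convergence proves the claim for $N_1$, and $N_2$ is treated in the same way.

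*Step 3: weighting the pairs.* Let $\bar p$ be the density of $X$ averaged over small cubes. Apply Lemma B.1 with
$$\varpi=\bar p,\qquad\psi=1\{\|F\|^2\le2\log(1/r)\},$$
and set $\omega=0$ on the blocks where $\psi$ vanishes. On the other blocks, for large $n$, we have $\bar p\ge r/C$ and may take $C_1=2\kappa^{2d}$. With $w:=\omega\bar p$,
$$\|w\|_\infty\le C,\qquad\|\omega\|_\infty\le C/r,\qquad{\rm E}[\omega^2\bar p]\le C\,{\rm vol}({\rm supp}\,\omega)\lesssim1 .$$
By (B.4) and the normal tail bound, every bounded function $k$ satisfies
$$|{\rm E}[(w-1)Tk]|+\|{\rm E}[(w-1)U\,Tk]\|\lesssim r\|k\|_\infty.\tag{B.7}$$

Let $k_1,k_2$ be step functions with sup-norms $\lesssim1$. Then
$$\sum_{a,c,\tilde c}\omega(a)k_1(c)k_2(\tilde c)\,\pi_1(a,c,\tilde c)={\rm E}[w\,\Pi Tk_1\,\Pi Tk_2],$$
where $\Pi$ is conditional expectation given the small cube containing $X$. Since $w$ is constant on small cubes, removing both $\Pi$'s changes the right-hand side by a weighted conditional covariance of Lipschitz functions. This change is $\lesssim h^2{\rm E}|w|$.

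The same holds under $\tilde\theta$, with the same $\omega$ and with $\tilde w:=\omega\tilde{\bar p}$. For any bounded array $v$,
$$\Big|\sum v(\tilde\pi_1-\pi_1)\Big|\le2H\Big(\sum v^2\pi_1\Big)^{1/2}+H^2\|v\|_\infty ,$$
where $H$ is the distance in (B.5). It follows that $\tilde{\rm E}|\tilde w|\lesssim1$ and
$${\rm E}[w\,Tk_1\,Tk_2]\approx\tilde{\rm E}[\tilde w\,\tilde Tk_1\,\tilde Tk_2].\tag{B.8}$$
Likewise, the table $\pi_0$ gives ${\rm E}[k_1(X)k_2(Y)]\approx\tilde{\rm E}[k_1(X)k_2(Y)]$. Note that $\|\tilde w\|_\infty\le C/r$, so errors of the size in (B.6) remain negligible after weighting.

*Step 4: the weights also work under $\tilde\theta$.* Taking $k_2=1$ in (B.8) and using (B.7), we obtain
$$\tilde{\rm E}[(\tilde w-1)\tilde Tk]\approx0\tag{B.9}$$
for every step function $k$ with $\|k\|_\infty\lesssim1$.

Regard such a $k$ as a function of $v=\tilde G(y)$. Convolve it with a smooth compactly supported kernel of order $J$ and bandwidth $b$. The result $\psi$ satisfies $\|\tilde T(\psi-k)\|_\infty\lesssim n^{-2}$ and $\|\psi\|_\infty+\|\nabla\psi\|_\infty\lesssim1$. Gaussian integration by parts gives
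$$\tilde\Omega'\tilde U\,\tilde T\psi=\tilde T\big(v\psi-\tilde\Sigma\nabla\psi\big).$$
Replace $v$ with $\tau(v)$, and then use Lemma B.1 to replace the function on the right with a step function. The total error is $\lesssim n^{-2}$ in $L^2$. Hence (B.9) yields
$$\tilde{\rm E}[(\tilde w-1)\,\tilde\Omega'\tilde U\,\tilde Tk]\approx0.\tag{B.10}$$

*Step 5: comparison of the spectra.* Apply (B.8) to the components of $g$ and $\tilde g$. By (B.6) and (B.7),
$${\rm E}[w\,Tg\,(T\tilde g)']\approx\Omega'{\rm E}[U\tilde g(Y)']=\Omega'\Omega N_2 .$$
By (B.6), (B.10), and the comparison of the tables $\pi_0$,
$$\tilde{\rm E}[\tilde w\,\tilde Tg\,(\tilde T\tilde g)']\approx\tilde{\rm E}[g(Y)\tilde U']\tilde\Omega\approx\tilde{\rm E}[g(Y)\tilde f(X)']\tilde\Omega\approx{\rm E}[g(Y)\tilde f(X)']\tilde\Omega\approx\Omega'N_1\tilde\Omega .$$
Exchanging the two blocks gives $\Omega\Omega'N_1\approx\Omega N_2\tilde\Omega'$. Together, these relations read
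$$\Lambda(\Lambda N-N\tilde\Lambda)\approx0,\qquad\text{where}\quad\Lambda:=\begin{pmatrix}0&\Omega\\ \Omega'&0\end{pmatrix},\quad N:={\rm diag}(N_1,N_2).$$

Let $s_i$ and $\tilde s_j$ be the eigenvalues of $\Lambda$ and $\tilde\Lambda$. Let $N_{ij}$ be the entries of $N$ with respect to the corresponding orthonormal eigenbases. Then
$$s_i(s_i-\tilde s_j)N_{ij}\approx0\qquad\text{for all }i,j.$$
By Step 2, the $N_{ij}$ are bounded and their determinant tends to one in absolute value. Hence there is a permutation $\sigma$ such that all $|N_{i\sigma(i)}|$ are bounded away from zero. Therefore
$$s_i^2-\tilde s_{\sigma(i)}^2\le2|s_i(s_i-\tilde s_{\sigma(i)})|\lesssim r .$$
The eigenvalues of $\Lambda$ are the $\pm\rho_j$, together with zeros. Ordering their squares gives $(\rho_j^2-\tilde\rho_j^2)_+\lesssim r$. Since (B.5) is symmetric in $\theta$ and $\tilde\theta$, the reverse bound also holds. Choosing $\eta$ small enough completes the proof. $\square$
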